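# The asymmetric inclusion process converges to the KPZ fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the height function of the stationary asymmetric simple inclusion process on $\mathbb Z$ converges to the KPZ fixed point under 1:2:3 scaling. The asymmetry is fixed and arbitrary, as are the density and the diffusion parameter. In particular, the current across a characteristic has fluctuations of order $t^{1/3}$ with a Baik–Rains limit. The main ingredient is a comparison with a last passage model. It needs no monotonicity of the inclusion process and allows the sector constant to diverge with the size of the system.

*Keywords.* Inclusion process, strong KPZ universality, KPZ fixed point, sector condition.

*MSC classification.* Primary: 60K35. Secondary: 82C22.

## 1 Introduction

The Kardar–Parisi–Zhang (KPZ) universality conjecture for driven particle systems in one dimension has two forms. In the weak form, the asymmetry vanishes with the scaling parameter and the limit is the stochastic Burgers equation [BG, GJ]. In the strong form, the dynamics is held fixed and the limit is the KPZ fixed point [MQR]. Gabriel [Ga] recently proved the weak form for the stationary inclusion process. That work was motivated by the prediction of KPZ statistics in bosonic transport [MHGGR], which concerns a fixed asymmetry. Here we prove the strong form for the stationary process, for all values of its parameters.

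The inclusion process lacks the structure on which results at fixed asymmetry usually rest. No exact solution is known, the natural coupling is not monotone, and the rates grow quadratically in the occupation numbers. To our knowledge, even the order of its current fluctuations was open.

### 1.1 The inclusion process

Fix $\alpha>0$ and $\beta\in(0,1]$. In a configuration $\eta\in\mathbb N_0^{\mathbb Z}$, a particle moves from $x$ to $x\pm1$ at rate
$$\tfrac12(1\pm\beta)\,\eta_x(\alpha+\eta_{x\pm1}).\tag{1.1}$$
The case $\beta=1$ is totally asymmetric, and $\alpha=1$ is the bosonic case. For each density $\rho>0$, the product measure $\nu_\rho$ with marginals
$$\nu_\rho(\eta_x=k)\propto\frac{\Gamma(\alpha+k)}{\Gamma(\alpha)\,k!}\Big(\frac{\rho}{\alpha+\rho}\Big)^k$$
is invariant [GRV]. Its variance and flux are
$$\chi=\rho+\rho^2/\alpha,\qquad j(\rho)=\beta\rho(\alpha+\rho).$$
By the stationary process on $\mathbb Z$ we mean the limit of the stationary processes on growing tori. This limit exists by [Ga, Proposition A.1].

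### 1.2 Height function and main results

Let $h(t,0)$ be the net number of jumps from $0$ to $1$ up to time $t$, and set $h(t,x-1)-h(t,x)=\eta_x(t)$. For a spatial scale $L$ put $T=L^{3/2}/(\beta\sqrt{8\chi})$ and
$$\mathfrak h_L(t,x)=\frac{h(Tt,\lfloor z\rfloor)-j(\rho)Tt+\rho z}{\sqrt{\chi L/2}},\qquad z=Lx+j'(\rho)Tt.\tag{1.2}$$
The stationary KPZ fixed point is
$$\mathfrak h(t,x)=\sup_{y\in\mathbb R}\big\{\mathfrak h(0,y)+\mathcal L(y,0;x,t)\big\}.$$
Here $\mathfrak h(0,\cdot)$ is a two-sided Brownian motion of variance $2$, and $\mathcal L$ is an independent directed landscape [DOV].

**Theorem 1.1 (Strong KPZ universality).** *Let $\alpha,\rho>0$ and $\beta\in(0,1]$. For all $t_1,\dots,t_k\ge0$, the functions $\mathfrak h_L(t_1,\cdot),\dots,\mathfrak h_L(t_k,\cdot)$ converge jointly in law, as $L\to\infty$, to $\mathfrak h(t_1,\cdot),\dots,\mathfrak h(t_k,\cdot)$. The topology is that of locally uniform convergence.*

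**Corollary 1.2.** *As $t\to\infty$,*
$$\frac{h(t,\lfloor j'(\rho)t\rfloor)+\beta\rho^2t}{(\beta\chi^2t)^{1/3}}$$
*converges in law to the Baik–Rains distribution. Moreover, for Schwartz functions $\varphi$, the density fluctuation field*
$$L^{-1/2}\sum_x\varphi\big((x-j'(\rho)Tt)/L\big)\,(\eta_x(Tt)-\rho)$$
*converges in finite-dimensional distributions to $\sqrt{\chi/2}\int\varphi'(x)\mathfrak h(t,x)\,dx$.*

We treat only stationary initial data. We do not claim tightness in time or convergence of moments.

Convergence to the KPZ fixed point is known for integrable models [MQR, DV, ACH], and the exponent $1/3$ for classes of monotone processes [BKS]. The closest works in method are those of Quastel and Valkó [QV] and of Quastel and Sarkar [QS]. They compare finite-range exclusion processes with TASEP through the sector condition of Xu and Varadhan [Va]. We take from them the idea of comparing with an integrable process that has the same invariant measure, but we use none of their results.

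Two further ideas are needed. First, the comparison error is a pairing between gradients of a forward and a backward solution. We show that the two are almost orthogonal, because one lives near local maxima of the height and the other near local minima. Second, the sector constant of the inclusion process is unbounded, and truncation only reduces it to a power of the logarithm of the volume. We overcome this by an induction on scales, in which each scale doubles the number of terms controlled in a perturbation series.

## 2 Preliminaries and proof strategy

### 2.1 A common state space

Our reference model has geometric occupation numbers. We place it on the same probability space as the inclusion process by using the infinite divisibility of negative binomial laws.

Fix a large integer $N$, and put $n=\lfloor\alpha N\rfloor$ and $m=\lfloor\rho N\rfloor$. In Sections 2–4, $\alpha$ stands for $n/N$. Partition the circle $\mathbb R/n\mathbb Z$ in two ways: into *cells* $[x,x+1)$ and into *sites* $[\alpha i,\alpha(i+1))$. Non-empty intersections of a cell and a site are called *atoms*. Their lengths lie in $[1/N,1]$.

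A state is a non-decreasing sequence $\zeta=(\zeta_k)_{k\in\mathbb Z}$ of atoms of the line with $\zeta_{k+m}=\zeta_k+n$, taken modulo translation by $n$. We call $k$ the *label* of a particle. On the finite set $\Omega$ of states, let
$$\pi(\zeta)\propto\prod_{\text{atoms }A}\frac{\Gamma(|A|+\zeta(A))}{\Gamma(|A|)\,\zeta(A)!},$$
where $\zeta(A)$ is the number of particles in $A$.

Write $\eta_i$ and $\xi_x$ for the occupations of site $i$ and cell $x$. Write $Y_k$ for the cell of particle $k$, and put $H(x)=\max\{k:Y_k<x\}$. Under $\pi$, the law of $\eta$ is that of independent negative binomial variables conditioned on their sum. The vector $\xi$ is uniform given its sum, and so is the vector of gaps $Y_k-Y_{k-1}$.

Let $C$ be an arc made of atoms. The *fibre* of $\zeta$ consists of the states obtained by rearranging the particles inside $C$. We write $E_C$ for conditional expectation on fibres. To *refresh* $C$ is to resample from this conditional law. An operator *acts within* $C$ if on each fibre it is a matrix depending only on the number of particles in $C$.

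We use two generators on $\Omega$.

- The reference generator is $\mathcal G^0=\sum_x\mathcal G^0_x$. Under $\mathcal G^0_x$, each particle in cell $x$ rings at rate one. It then moves to cell $x+1$ together with all higher labels in its cell, and both cells are refreshed. Each of the two cells is also refreshed at rate one.
- The inclusion generator is $\mathcal G^1=\sum_i\mathcal G^1_i$. Under $\mathcal G^1_i$, particles jump between sites $i$ and $i+1$, preserving their order, at the rates (1.1) divided by $\beta\alpha^2$. Both sites are refreshed after each jump, and also at rate one.

Under $\mathcal G^1$, the process $\eta$ is a time change of the inclusion process. Comparing flow into and out of a state gives, for adjoints in $L^2(\pi)$,
$$(\mathcal G^0_x)^*1=\xi_{x+1}-\xi_x,\qquad(\mathcal G^1_i)^*1=(\eta_{i+1}-\eta_i)/\alpha.\tag{2.1}$$
Thus $\pi$ is invariant for both generators. The adjoint of $\mathcal G^0$ is its mirror image under $(k,\zeta_k)\mapsto(-k,-\zeta_k)$. We call it the *backward* dynamics.

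Under $\mathcal G^0$, the cells evolve by last passage percolation across Poisson lines:
$$Y_k(t)=\max_{j\le k}\{Y_j(0)+\mathsf L(j;k,t)\}.\tag{2.2}$$
Here $\mathsf L(j;k,t)$ is the largest number of rings, at distinct times, collected by a non-decreasing path from label $j$ at time $0$ to label $k$ at time $t$. We put
$$\gamma=n/m,\qquad w=1+1/\gamma,\qquad v=\gamma^{-2}.$$
These are the mean gap, the particle speed and the characteristic speed in label space.

**Conventions.** Let
$$\ell=\exp\big((\log N)^{1/3}\big),\qquad K=\exp\big((\log N)^{2/3}\big).$$
Constants $c,C>0$ do not depend on $N$. We write $A\lesssim B$ if $A\le\ell^CB$. A quantity is *negligible* if it is at most $\exp(-\ell^c)$. It remains so after multiplication by $\exp((\log N)^C)$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

### 2.2 Generator decomposition

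The identities (2.1) express that the two models have the same flux at every density. This yields a local sector condition. Fix an integer $a\ge\alpha+2$ and let $\Lambda_x=[x-2a,x+2a+2)$.

**Lemma 2.1.** *There are operators $e_x$ and $M_x$ acting within $\Lambda_x$, with $e_x$ symmetric and non-negative, such that $\nabla f=(e_x^{1/2}f)_x$ and $M=\bigoplus_xM_x$ satisfy the following in $L^2(\pi)$.*

1. *$e_x1=0$ and $\|\nabla f\|^2=\langle f,-\mathcal G^0f\rangle$.*
2. *$\langle F,MF\rangle\ge(\log N)^{-C}\|F\|^2$ for every field $F=(F_x)$, and $\|M\|\le(\log N)^C$.*
3. *The operator $\tilde{\mathcal G}=\mathcal G^0+\nabla^*(1-M)\nabla$ satisfies $\|(\tilde{\mathcal G}-\mathcal G^1)f\|\le e^{-c\log^2N}\|f\|_\infty$.*

*Proof.* **Step 1.** *Cancellation of the flux.* Let $i(x)$ be the site containing the point $x$, and let $[x]=\{i:i(x)\le i<i(x+1)\}$. Put $\psi_x=\eta_{i(x)}/\alpha-\xi_x$ and $C_x=[x-a,x+a)$. Conditional mean occupations are proportional to length, so $E_{C_x}\psi_x=0$. Define
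$$B_xf=\sum_{i\in[x]}\mathcal G^1_if-\mathcal G^0_xf+E_{C_x}[\psi_xf]-E_{C_{x+1}}[\psi_{x+1}f].$$
Then $B_x$ acts within $\Lambda_x$ and $\sum_xB_x=\mathcal G^1-\mathcal G^0$. By (2.1), $B_x1=B_x^*1=0$.

**Step 2.** *Local spectral gaps.* Let $d^0_x$ and $d^1_i$ be the symmetric operators whose quadratic forms are half the mean squared jump per unit time under $\mathcal G^0_x$ and $\mathcal G^1_i$. Put
$$e_x=\frac1{4a+1}\sum_{|y-x|\le2a}d^0_y,\qquad e^1_x=\frac1{2a+1}\sum_{|y-x|\le a}\ \sum_{i\in[y]}d^1_i.$$
Their sums over $x$ are minus the symmetric parts of $\mathcal G^0$ and $\mathcal G^1$. The sites involved in $e^1_x$ form an arc $C'\subset\Lambda_x$ containing cells $x$ and $x+1$.

Call a fibre of $\Lambda_x$ *light* if it has at most $\log^2N$ particles. On light fibres, with $\kappa=(\log N)^{-C}$,
$$e_x\ge\kappa(1-E_{\Lambda_x}),\qquad e^1_x\ge\kappa(1-E_{C'}).$$
Indeed, the refresh terms control the variance given the cell (respectively site) occupations. The occupations form a connected chain with at most $(\log N)^C$ states. Each state has probability at least $(\log N)^{-C}$, and the jump rates are bounded below. A path argument and Jensen's inequality therefore control the remaining variance.

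After decreasing $\kappa$, the operators $d^0_x,e_x,e^1_x,B_x$ have norm at most $1/\kappa$ on light fibres. In particular, $e^1_x\ge\kappa^2d^0_x$ there.

**Step 3.** *Definition of $M$.* Put
$$D_x=e^1_x-\kappa^2d^0_x+\kappa^2e_x-\tfrac12(B_x-B_x^*).$$
Then $\mathcal G^1=\mathcal G^0+\sum_x(e_x-D_x)$ and $D_x1=D_x^*1=0$. On light fibres, the symmetric part of $D_x$ dominates $\kappa^2e_x$.

Let $M_x=e_x^{-1/2}D_xe_x^{-1/2}$ on mean-zero functions on light fibres. Let $M_x$ be the identity on constants and on all other fibres. This gives 1 and 2. The difference $\tilde{\mathcal G}-\mathcal G^1$ involves only fibres that are not light. These have probability at most $e^{-c\log^2N}$, which gives 3. ∎

The arc $\Lambda_x$ has boundedly many atoms, so every state in one of its fibres has conditional probability at least $N^{-C}$. Hence an operator acting within $\Lambda_x$ with polynomially bounded $L^2$ norm also has polynomially bounded $L^\infty$ norm.

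### 2.3 Slow functions and the comparison principle

We now treat time as part of the state. Norms and inner products refer to $L^2(\mathbb R\times\Omega,dt\otimes\pi)$, with a sum over $x$ for fields. Put
$$\|f\|_*^2=\int\sup_\zeta|f(t,\zeta)|^2dt,$$
with the supremum also over $x$ for fields. We call $f$ *tame* if $\|f\|_*\le\exp((\log N)^C)$, where $C$ is arbitrary but fixed.

Let $\mathbf P_\theta f(t)=e^{\theta\mathcal G^0}f(t+\theta)$. This semigroup has generator $\mathbf G=\partial_t+\mathcal G^0$ and resolvent $R_\mu=(\mu-\mathbf G)^{-1}$. Define $R^1_\mu$ and $\tilde R_\mu$ in the same way from $\mathcal G^1$ and $\tilde{\mathcal G}$. Theorem 1.1 will follow from the next result.

**Proposition 2.2 (Comparison principle).** *For $N^{-1}\le\lambda\le N^{-1/100}$ and all $f,g$,*
$$|\langle f,\lambda(R^1_\lambda-R_\lambda)g\rangle|\le K^{-1/6}\|f\|_*\|g\|_*.$$

We repeatedly use the energy identity
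$$\|f\|^2-\|\mathbf P_tf\|^2=2\int_0^t\|\nabla\mathbf P_\theta f\|^2d\theta.\tag{2.3}$$
Call $U$ *forward $\mu$-slow* if $\|\nabla U\|\le1$ and $\|\mathbf GU\|^2\le\mu$. Define *backward $\mu$-slow* with $\mathbf G^*$ in place of $\mathbf G$.

If $U$ is forward $\mu$-slow and $t\le1/\mu$, then
$$\|\nabla(\mathbf P_tU-U)\|^2\le t\mu,\qquad\langle U,U-\mathbf P_tU\rangle\le5t.\tag{2.4}$$
The first bound follows from $\mathbf P_tU-U=\int_0^t\mathbf P_\theta\mathbf GU\,d\theta$ and (2.3). For the second, write the left side as $\frac12\|U-\mathbf P_tU\|^2+\int_0^t\|\nabla\mathbf P_\theta U\|^2d\theta$.

The perturbation series is built from the Cayley transforms
$$\Phi=(M+1)^{-1}(M-1),\qquad\Theta_\mu=1-2\nabla R_\mu\nabla^*,$$
as in the splitting method of Peaceman and Rachford [PR]. For $u=R_\mu\nabla^*F$ we have $\mu\|u\|^2+\|\nabla u\|^2=\langle F,\nabla u\rangle$. Together with Lemma 2.1, this gives
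$$\|\Theta_\mu F\|^2+4\mu\|R_\mu\nabla^*F\|^2=\|F\|^2,\qquad\|\Phi\|\le1-(\log N)^{-C_0}.\tag{2.5}$$
For $\mu\ge1/N$, the operators $\nabla,\nabla^*,\Phi,R_\mu$ have norm at most $N^C$ with respect to $\|\cdot\|_*$.

**Proposition 2.3 (Orthogonality).** *Let $N^{-1/100}\le\mu\le K^{-2}$ and $0\le k\le(\log N)^C$. Let $U$ be forward and $V$ backward $\mu K^{-2}$-slow, both tame. Then*
$$|\langle\nabla V,(\Phi\Theta_\mu)^k\Phi\nabla U\rangle|\le K^{-1/5}.$$

The reason is as follows. Once the future clocks are fixed, $U$ depends only on the configuration near the maximisers in (2.2). Likewise, $V$ depends only on the configuration near the minimisers for the backward dynamics. A given place is unlikely to be both, and $(\Phi\Theta_\mu)^k\Phi$ is too local to turn one kind of place into the other.

Section 3 proves Proposition 2.3, and Section 4 deduces Proposition 2.2.

## 3 Orthogonality of forward and backward gradients

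Throughout this section the dynamics is the reference dynamics. Every statement has a backward counterpart by mirror symmetry.

### 3.1 Exposed labels

A *characteristic* is a line along which the label grows at speed $v$. Put $y_k=Y_k-\gamma k$. A state is *regular* if $|y_k-y_j|\le\ell|k-j|^{1/2}$ for all $j,k$. In a regular state, gaps and cell occupations are at most $\ell^3/2$, and an arc of length $r\ge\ell^{10}$ contains order $r$ particles.

**Lemma 3.1.** *Let $\ell^4\le t\le N^{1/10}$ and $u=\ell t^{2/3}$, and start from $\pi$. The following hold w.o.p.*

*(i) The state is regular throughout $[0,t]$, and each cell is refreshed in every subinterval of length $\ell$.*

*(ii) For all $k$ and $\theta\le t$, the maximum (2.2) for $Y_k(\theta)$ is attained by a path within distance $u$ of the characteristic through $(k,\theta)$.*

*(iii) For a given $\theta\le t$, we have $|y_k(\theta)-y_j(0)-w\theta|\lesssim t^{1/3}$ whenever $|k-j-v\theta|\le2$.*

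*(iv) If $|k-j-vt|\le3u$, every maximising path for $\mathsf L(j;k,t)$ stays within $10u$ of the characteristic through $(j,0)$.*

Given $Y$ and clocks on $[0,s]$, call a label $j$ *$\sigma$-exposed at horizon $s$* if there is $k$ with $|k-j-vs|\le\ell s^{2/3}$ such that
$$Y_i+\mathsf L(i;k,s)\le Y_j+\mathsf L(j;k,s)+\sigma\qquad\text{for all }|i-j|\le s^{2/3}.$$

Two properties are immediate. If $Y$ changes by at most $\delta$, up to an additive constant, a $\sigma$-exposed label remains $(\sigma+2\delta)$-exposed. Also, suppose two configurations satisfy (ii) with $t=s$ and agree at every label that is $0$-exposed for either. Then they have the same $Y(s)$.

**Lemma 3.2.** *Let $\ell^4\le s\le N^{1/10}/2$ and $\sigma\ge1$. Let $J$ be an interval of at most $\sigma^2$ labels, and fix any $Y$ for which $y$ oscillates by at most $\sigma$ on $J$. Let $p^+$ and $p^-$ be the probabilities that $J$ contains a $\sigma$-exposed label for the forward and backward dynamics, with horizons in $[s,2s]$. Then*
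$$p^+p^-\lesssim\sigma^4s^{-4/3}.$$

Both lemmas are proved in Appendix A.

We always couple two copies of the process with the same clocks. A refresh caused by the same ring uses the same uniform variable in both. Suppose (i) holds for both copies, and their cells agree at labels within $\ell^3$ of $k$ during $[\theta-\ell,\theta]$. Then $\zeta_k(\theta)=\zeta'_k(\theta)$, because the last refresh of that cell is the same in both. For $\theta<\ell$, the same holds if the cells agree during $[0,\theta]$ and $\zeta_k(0)=\zeta'_k(0)$.

We also use an elementary bound. Let $X$ be a function of independent variables. Let the $\sigma$-algebras $\mathcal F_b$ be generated by subfamilies of these variables, each meeting at most $D$ of the others. Then
$$\sum_b\operatorname{Var}E[X|\mathcal F_b]\le(D+1)\operatorname{Var}X.\tag{3.1}$$
To see this, split the subfamilies into $D+1$ classes of disjoint ones and use orthogonality.

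### 3.2 A Poincaré inequality at the KPZ scale

A *grid of mesh $r$* is a set of integer points of the circle with consecutive distances in $[r/2,4r]$. It cuts the circle into *blocks*. Let $\mathcal E$ be conditional expectation given the values of $H$ on the grid. Given these values, the blocks are independent.

**Lemma 3.3.** *For $\ell^{10}\le r\le N^{1/20}$ there is $t\lesssim r^{3/2}$ such that every tame $f$ satisfies, up to a negligible error,*
$$\|f-\mathcal Ef\|^2\lesssim\langle f,f-\mathbf P_tf\rangle.$$

*Proof.* **Step 1.** *Two kinds of blocks.* For each value of the grid data choose a regular state $\bar\zeta$ with these data. Values admitting no such state have negligible probability.

Let $J_I$ be the set of labels in block $I$. Take $\sigma=\ell^Cr^{1/2}$ large enough that $J_I$ and $\bar Y$ satisfy the hypotheses of Lemma 3.2. We also require that every regular state with the same grid data has $\sup_k|Y_k-\bar Y_k|\le\sigma/2$.

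Take $s=\ell^{C'}r^{3/2}$ large enough that Lemma 3.2 gives $p^+_Ip^-_I\le1/4$, and put $t=s+\ell$. Let $\mathcal E^+$ average over the blocks with $p_I^+\le1/2$. Let $\mathcal E^-$ average over the remaining blocks, which have $p^-_I\le1/2$. These are commuting projections with product $\mathcal E$, so
$$\|f-\mathcal Ef\|^2\le\|f-\mathcal E^+f\|^2+\|f-\mathcal E^-f\|^2.$$
Moreover,
$$2\langle f,f-\mathbf P_tf\rangle=\|f-\mathbf P_tf\|^2+\big(\|f\|^2-\|\mathbf P_tf\|^2\big),$$
and the same holds with $\mathbf P_t^*$. By symmetry it therefore suffices to show, up to a negligible error,
$$\|(1-\mathcal E^+)\mathbf P_tf\|^2\lesssim\|f\|^2-\|\mathbf P_tf\|^2.\tag{3.2}$$

**Step 2.** *Forgetting a block.* Fix the initial time and suppress it from the notation. Let $X(\zeta)$ be the value of $f$ after running from $\zeta$ for time $t$, and let $g(\zeta)=E[X|\zeta]$. Let $\zeta^I$ be $\zeta$ with block $I$ refreshed.

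Suppose $p_I^+\le1/2$. On the event that $J_I$ contains no $\sigma$-exposed label for $\bar Y$, the copies from $\zeta$ and $\zeta^I$ have the same $Y(s)$ w.o.p. They then have the same state at time $t$ w.o.p.

By Lemma 3.1(iv), this event coincides w.o.p. with an event $\mathcal D_I$ determined by the clocks in a tube of width $C\ell s^{2/3}$ around a characteristic from $J_I$. We have $P(\mathcal D_I)\ge1/3$.

Let $X_I$ be the conditional expectation of $X$ given the initial state and the clocks in this tube. On $\mathcal D_I$, the difference $X_I(\zeta)-X_I(\zeta^I)$ is negligible in $L^2$. Since $g$ does not depend on the clocks, we obtain, up to a negligible error,
$$\tfrac13E\big[1_{\{p_I^+\le1/2\}}|g(\zeta)-g(\zeta^I)|^2\big]\le6\,E|X_I(\zeta)-g(\zeta)|^2.$$

Each tube meets $\lesssim1$ others. By (3.1), the right sides sum to $\lesssim E\operatorname{Var}(X|\zeta)$. By the Efron–Stein inequality, the sum of the left sides controls $E|g-\mathcal E^+g|^2$. Integrating over the initial time gives (3.2). ∎

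### 3.3 Freezing the clocks

Fix $\mu$ as in Proposition 2.3 and put
$$t_\mu=1/\mu,\qquad r=t_\mu^{2/3},\qquad s=K^{3/2}t_\mu.$$
Let $\omega$ consist of a horizon $\tau$, uniform on $[s,2s]$, and a realisation of the particle clocks on $[0,\tau]$. At time $t$ we use these clocks with their labels shifted by $\lfloor vt\rfloor$.

For a function $f$ of $(t,Y)$, put
$$f^\omega(t,\zeta)=f(t+\tau,Y(\tau)),$$
where $Y(\tau)$ evolves from $\zeta$ with the shifted clocks. Averaging over the clocks gives $\mathbf P_\tau f$. Let $\mathcal X_{d,\sigma}(t,\zeta)$ be the set of labels within distance $d$ of a label that is $\sigma$-exposed for the shifted clocks.

**Lemma 3.4.** *Let $f$ be a tame function of $(t,Y)$, let $\theta\le t_\mu$, and let $k\le(\log N)^C$. Let $F$ be either $\nabla\mathbf P_\theta f^\omega$ or $(\Phi\Theta_\mu)^k\Phi\nabla\mathbf P_\theta f^\omega$. There are $d\lesssim r$ and $\sigma\lesssim r^{1/2}$ such that*
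$$E_\omega\sum_x\big\|F_x1_{\{H(x)\notin\mathcal X_{d,\sigma}\}}\big\|^2$$
*is negligible, uniformly in $\theta$.*

*Proof.* Say that $g$ is *$(d,\sigma)$-shielded with error $b\ge0$* if
$$|g(t,\zeta)-g(t,\zeta')|\le b(t,\zeta)+b(t,\zeta')$$
whenever $\zeta$ and $\zeta'$ agree at all labels in $\mathcal X_{d,\sigma}(t,\zeta)\cup\mathcal X_{d,\sigma}(t,\zeta')$. A field $F$ is shielded if each $F_x$ is shielded and $|F_x|\le b$ when $H(x)\notin\mathcal X_{d,\sigma}$. The size of the error is $(E_\omega\|b\|^2)^{1/2}$.

By Lemma 3.1(ii), $f^\omega$ is $(0,0)$-shielded with negligible error. We show that each operator involved preserves shielding. Each increases $d$ by $\lesssim r$ and $\sigma$ by $\lesssim r^{1/2}$. Each multiplies the size of the error by at most $N^C$ and adds a negligible term. The constants are uniform, and at most $(\log N)^C$ operators are applied, so this proves the lemma.

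**Step 1.** *The semigroup.* Let $\theta\le\ell t_\mu$, and apply Lemma 3.1 with $t=\ell t_\mu$. By (iii), the profile $y$ seen in the moving frame changes by at most $\delta\lesssim r^{1/2}$, up to a constant. Thus a label in $\mathcal X_{d,\sigma}$ at the final time, traced back along a characteristic, lies in $\mathcal X_{d+2,\sigma+2\delta}$ at the initial time.

By (ii) and the coupling described in Section 3.1, the final position of that particle is determined by the initial positions within distance $d_1\lesssim r$ of the traced-back label. Hence two copies that initially agree on both sets $\mathcal X_{d+d_1+2,\sigma+2\delta}$ finally agree on both sets $\mathcal X_{d,\sigma}$, unless (i)–(iii) fail for one of them.

So $\mathbf P_\theta g$ is shielded, with error
$$\mathbf P_\theta b+2\|g(t+\theta)\|_\infty P_\zeta(\text{(i)–(iii) fail}).$$
The conclusion extends to $R_\mu=\int_0^\infty e^{-\mu\theta}\mathbf P_\theta\,d\theta$, since times beyond $\ell t_\mu$ contribute negligibly.

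**Step 2.** *Local operators.* Let $Q$ act within $\Lambda_x$ with norm at most $N^C$, and let $g$ be shielded. Assume that either $Q1=0$, or $|g|\le b$ when $H(x)\notin\mathcal X_{d,\sigma}$. Irregular states can be absorbed in the error.

In the fibre of a regular state, fewer than $\ell^4$ particles move, each by a bounded distance. Let $\mathcal X^i$ denote $\mathcal X_{d,\sigma}$ with both parameters increased by $2i\ell^4$.

If $H(x)\notin\mathcal X^1(t,\zeta)$, then no label in $\Lambda_x$ belongs to $\mathcal X_{d,\sigma}$ for any state of the fibre. Up to the error, $g$ is then constant on the fibre in the first case, and zero in the second. Thus $|Qg|\le N^CE_{\Lambda_x}b$.

Now let $\zeta,\zeta'$ agree on both sets $\mathcal X^2$. If $H(x)\notin\mathcal X^1$ for both states, the preceding bound applies to both. Otherwise they agree on $\Lambda_x$, including the labels. Their fibres can then be matched in pairs that agree on both sets $\mathcal X_{d,\sigma}$, and $Q$ acts on the two fibres by the same matrix.

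In either case $Qg$ is shielded with the enlarged parameters. This covers $\nabla$, $\nabla^*$ and $\Phi$, and with Step 1 it covers $\Theta_\mu$. ∎

### 3.4 Proof of Proposition 2.3

**Step 1.** *Smoothing.* Let $r_1=K^{2/3}r$. Take a grid with spacings in $[r_1,2r_1]$, and a second grid formed by its rounded midpoints. Denote their conditional expectations by $\mathcal E$ and $\mathcal E'$. Put $W=\mathcal E'U$ and $\hat U=\mathcal EW$. Lemma 3.3 and (2.4) give
$$\|U-\hat U\|^2+\|W-\hat U\|^2\lesssim r_1^{3/2}=Kt_\mu.\tag{3.3}$$
Define
$$U^\omega=\frac1{t_\mu}\int_0^{t_\mu}\mathbf P_\theta\hat U^\omega\,d\theta,\qquad\bar U=E_\omega U^\omega.$$
Thus $\bar U$ is the average of $\mathbf P_{\theta+\tau}\hat U$ over $\theta$ and $\tau$. Apply (2.4) to $U$ and (2.3) to $U-\hat U$. This gives
$$\|\nabla(U-\bar U)\|^2\le Cs\mu K^{-2}+Cs^{-1}\|U-\hat U\|^2\lesssim K^{-1/2}.\tag{3.4}$$

**Step 2.** *Energy with frozen clocks.* We claim that
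$$E_\omega\|\nabla U^\omega\|^2\lesssim K^{2/3}.\tag{3.5}$$
By convexity and (2.3),
$$2t_\mu\|\nabla U^\omega\|^2\le\|\hat U^\omega\|^2-\|\mathbf P_{t_\mu}\hat U^\omega\|^2.$$
The right side is a time-integrated conditional variance. We run the process for time $t_\mu+\tau$, evaluate $\hat U$, and take the variance over the clocks in $[0,t_\mu]$ only.

Partition these clocks into strips parallel to the characteristics, of width of order $\ell s^{2/3}$. Let $\zeta$ be the final state, and let $\zeta^b$ be the final state after resampling strip $b$. Both have law $\pi$. By the Efron–Stein inequality, it suffices to bound $\sum_bE|\hat U(\zeta)-\hat U(\zeta^b)|^2$.

By Lemma 3.1(ii), w.o.p. the cells in $\zeta$ and $\zeta^b$ agree outside the interior of a label interval $J_b$ of length $C\ell s^{2/3}$. By (iii), the two copies differ by $\lesssim r^{1/2}$ at time $t_\mu$, and (2.2) does not increase this distance afterwards.

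Let $A_b$ be the arc of blocks from the one containing the first label of $J_b$ to the one containing the last. It is the same for both states and has $\lesssim K^{1/3}$ blocks. The grid values of $H$ differ only in its interior, and there by $\lesssim r^{1/2}$.

Given the grid values, the midpoint values of $H$ are independent. In a block with endpoint values $h<h'$ and half-lengths $a_1,a_2$, the midpoint value $z$ has weight
$$\binom{z-h+a_1-1}{a_1-1}\binom{h'-z+a_2-1}{a_2-1}.$$
Here $a_1$, $a_2$ and $h'-h$ are of order $r_1$, and $z$ lies w.o.p. within $\ell r_1^{1/2}$ of its mean. Raising $h'$ by one multiplies the weight by $(h'-z+a_2)/(h'-z+1)$. On the range just described, this factor is constant up to a relative error $\lesssim r_1^{-1/2}$. The same holds for a change of $h$.

Each unit change of an endpoint value thus has Hellinger distance $\lesssim r_1^{-1/2}$. The two joint laws of the midpoint values in $A_b$ therefore have Hellinger distance $\mathsf h$ with
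$$\mathsf h^2\lesssim K^{1/3}\,r/r_1=K^{-1/3}.$$

When $\mathsf h\le1/2$, the means of a function under two laws differ by at most $2\mathsf h$ times the sum of its two standard deviations. This follows from Cauchy–Schwarz after writing $dP-dQ=(\sqrt{dP}-\sqrt{dQ})(\sqrt{dP}+\sqrt{dQ})$.

Apply this to $W$ averaged over the midpoints outside $A_b$. Let $\mathsf v_b$ be the variance of this function given the grid values. Then w.o.p.
$$|\hat U(\zeta)-\hat U(\zeta^b)|^2\lesssim K^{-1/3}\big(\mathsf v_b(\zeta)+\mathsf v_b(\zeta^b)\big).$$
In a regular state the arcs $A_b$ have bounded overlap. By (3.1), the time integral of $\sum_bE\mathsf v_b$ is therefore at most $C\|W-\hat U\|^2$, up to a negligible error. Together with (3.3), this proves (3.5).

**Step 3.** *Separation of supports.* Construct $V^{\omega'}$ and $\bar V$ in the same way from the backward dynamics. Put $Z=(\Phi\Theta_\mu)^k\Phi$, which is a contraction.

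Let $p^\pm_x(t,\zeta)$ be the probabilities that $H(x)\in\mathcal X_{d,\sigma}(t,\zeta)$ for the two dynamics, with $d,\sigma$ from Lemma 3.4. That lemma and Cauchy–Schwarz give, up to errors negligible in $L^2$,
$$|(Z\nabla\bar U)_x|\le\big(p^+_x\,E_\omega|(Z\nabla U^\omega)_x|^2\big)^{1/2},$$
$$|(\nabla\bar V)_x|\le\big(p^-_x\,E_{\omega'}|(\nabla V^{\omega'})_x|^2\big)^{1/2}.$$
On regular states, Lemma 3.2 gives $p^+_xp^-_x\lesssim r^2s^{-4/3}=K^{-2}$. Irregular states contribute negligibly. By (3.5),
$$|\langle\nabla\bar V,Z\nabla\bar U\rangle|\lesssim K^{-1}K^{2/3}.$$
With (3.4) we obtain $|\langle\nabla V,Z\nabla U\rangle|\lesssim K^{-1/4}$. This is at most $K^{-1/5}$ for large $N$. ∎

## 4 Proof of the comparison principle

We may assume $\|f\|_*,\|g\|_*\le1$.

**Step 1.** *Series expansion.* We have
$$R^1_\lambda-\tilde R_\lambda=\tilde R_\lambda(\mathcal G^1-\tilde{\mathcal G})R^1_\lambda.$$
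The operator $\lambda\tilde R_\lambda$ contracts $\|\cdot\|$, because $\tilde{\mathcal G}$ is dissipative. The operator $\lambda R^1_\lambda$ contracts $\|\cdot\|_*$. By Lemma 2.1(3), we may replace $R^1_\lambda$ by $\tilde R_\lambda$ with error at most $Ne^{-c\log^2N}$.

Put $u=\tilde R_\lambda g$ and $F=(1-M)\nabla u$. Then $u=R_\lambda g+R_\lambda\nabla^*F$, so
$$\nabla u=\nabla R_\lambda g+\tfrac12(1-\Theta_\lambda)F.$$
Rearranging gives $F=\Phi(\Theta_\lambda F-2\nabla R_\lambda g)$. With $U=\sqrt\lambda R_\lambda g$ and $V=\sqrt\lambda R^*_\lambda f$, it follows that
$$\langle f,\lambda(\tilde R_\lambda-R_\lambda)g\rangle=-2\sum_{k\ge0}\langle\nabla V,(\Phi\Theta_\lambda)^k\Phi\nabla U\rangle.\tag{4.1}$$
The function $U$ is forward $4\lambda$-slow, and $V$ is backward $4\lambda$-slow.

Let $i_*$ be the least integer with $2^{i_*}\ge(\log N)^{C_0+2}$. By (2.5), the terms with $k\ge2^{i_*}$ contribute at most $e^{-c\log^2N}$.

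**Step 2.** *Doubling.* Put $\mu_i=K^{-2i-4}$. Since $i_*=O(\log\log N)$, we have $\mu_{i_*}=N^{-o(1)}\ge4\lambda$. Define
$$\varepsilon_0=K^{-1/5},\qquad\varepsilon_{i+1}=K^{-1/5}+2^{i+2}\varepsilon_i.$$
We prove by induction on $i\le i_*$ that
$$|\langle\nabla V,(\Phi\Theta_\lambda)^k\Phi\nabla U\rangle|\le\varepsilon_i\qquad\text{for }k<2^i,\tag{4.2}$$
whenever $U$ is forward and $V$ backward $\mu_i$-slow.

At level $i$ we require $\|U\|_*,\|V\|_*\le N^{C_1(i_*-i+1)2^{i_*}}$, with $C_1$ large. All these functions are tame with a common constant. The new functions constructed below satisfy the requirement at the next lower level.

The case $i=0$ is Proposition 2.3 with $k=0$. For the inductive step, we first observe that if $\|F\|\le1$, then
$$(\Theta_\lambda-\Theta_{\mu_i})F=2\nabla U',\qquad U'=(R_{\mu_i}-R_\lambda)\nabla^*F,$$
and $U'$ is forward $\mu_i$-slow. Indeed, $\|\nabla U'\|\le1$ since both $\Theta$'s are contractions. Also
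$$\mathbf GU'=\mu_iR_{\mu_i}\nabla^*F-\lambda R_\lambda\nabla^*F$$
has norm at most $\sqrt{\mu_i}$ by (2.5). Likewise, $(\Theta_\lambda-\Theta_{\mu_i})^*F$ is twice the gradient of a backward $\mu_i$-slow function.

Now let $U,V$ be $\mu_{i+1}$-slow and $k<2^{i+1}$. Replace the $k$ factors $\Theta_\lambda$ by $\Theta_{\mu_i}$ one at a time, starting in the middle and moving outwards. When a factor is replaced, it is separated from the nearer end by $k'<2^i$ factors, and none of these has yet been replaced.

If the nearer end is $V$, the error is
$$\big\langle\nabla V,(\Phi\Theta_\lambda)^{k'}\Phi\,(\Theta_\lambda-\Theta_{\mu_i})F\big\rangle$$
for some $F$ with $\|F\|\le1$. By the observation and the inductive hypothesis, it is at most $2\varepsilon_i$ in absolute value. If the nearer end is $U$, use the adjoint observation.

After all replacements we are left with $\langle\nabla V,(\Phi\Theta_{\mu_i})^k\Phi\nabla U\rangle$. This is at most $K^{-1/5}$ in absolute value by Proposition 2.3. Adding the errors proves (4.2) at level $i+1$.

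**Step 3.** *Conclusion.* The recursion gives
$$2^{i_*}\varepsilon_{i_*}\le2^{Ci_*^2}K^{-1/5}\le\ell K^{-1/5}.$$
Inserting this in (4.1) proves Proposition 2.2. ∎

## 5 Identification of the limit

*Proof of Theorem 1.1.* At a fixed time, $\mathfrak h_L(t,\cdot)-\mathfrak h_L(t,0)$ is a rescaled random walk. It therefore suffices to prove convergence of finite-dimensional distributions. Take $N=\lceil L^{20}\rceil$ and $\hat T=\beta(n/N)^2T$.

**Step 1.** *Reduction to the circle.* By the local limit theorem, the law of $(\eta_i)_{|i|\le L^3}$ under $\pi$ is within $o(1)$ of its law under $\nu_\rho$ in total variation. Couple the inclusion process on our circle with the stationary process on any torus of size at least $L^4$. Use the basic coupling in this window, up to time $L^{7/4}$.

By stationarity, with probability $1-o(1)$ no site in the window ever holds more than $\log^2L$ particles. The difference between $\alpha$ and $n/N$ then causes a discrepancy with probability $O(L^5/N)$. Discrepancies from the boundary advance at rate $O(\log^4L)$.

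Hence the two processes agree on $|i|\le L^2$ with probability $1-o(1)$. This is uniform in the size of the torus, so it holds for the process on $\mathbb Z$.

On the circle, $h(t,i)$ is minus the largest label in sites up to $i$, plus a constant. Let $\mathfrak h^1_L$ and $\mathfrak h^0_L$ be the rescalings (1.2) of this function of the state, at time $\hat Tt$, under $\mathcal G^1$ and $\mathcal G^0$.

**Step 2.** *The reference limit.* Put
$$\mathsf a=(w^2\gamma\hat T)^{1/3},\qquad\mathsf b=\frac{2\mathsf a^2}{\gamma(1+\gamma)}.$$
Dauvergne and Virág [DV] proved that last passage percolation across Poisson lines converges to the directed landscape. In our notation, with $j=\lfloor\mathsf by\rfloor$ and $k=\lfloor v\hat Tt+\mathsf bx\rfloor$,
$$\mathsf a^{-1}\big(\mathsf L(j;k,\hat Tt)-w\hat Tt-\gamma(k-j)\big)\Rightarrow\mathcal L(y,0;x,t),$$
uniformly on compact sets of $(y,x,t)$ with $t>0$.

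By Appendix A.1, we may replace the circle by $\mathbb Z$ with independent geometric gaps. Their variance is $\gamma(1+\gamma)$, so $\mathsf a^{-1}(y_{\lfloor\mathsf b\,\cdot\rfloor}(0)-y_0(0))$ converges to Brownian motion of variance $2$. By (A.1), the maximisers in (2.2) are tight on scale $\mathsf b$. Thus $\mathsf a^{-1}(y_k(\hat Tt)-y_0(0)-w\hat Tt)$ converges to $\mathfrak h$.

Choosing the labels so that $H(0)=0$ alters the law of only one gap, which changes $Y$ by $O(1)$. Passing from $Y$ to its inverse $H$ divides heights by $\gamma$, with an error $\lesssim\mathsf a^{1/2}$. Finally, up to errors $o(1)$,
$$\mathsf a/\gamma=\sqrt{\chi L/2},\qquad\mathsf b\gamma/\alpha=L,\qquad(w+\gamma v)\hat T/\alpha=j'(\rho)T,\qquad v\hat T=\beta\rho^2T.$$
Since $j(\rho)-\rho j'(\rho)=-\beta\rho^2$, we conclude that $\mathfrak h^0_L\Rightarrow\mathfrak h$.

**Step 3.** *Time-averaged comparison.* Fix $0=t_0<t_1<\dots<t_k$. A joint characteristic function of the rescaled heights has the form
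$$E\prod_{a=0}^kg_a(t_a,\zeta(\hat Tt_a)).$$
Here $g_a(t,\zeta)$ is the complex exponential of a linear combination of rescaled heights at time $t$. The factor $g_0$ includes the subtraction of the initial height at the origin. Heights are defined modulo $m$, so we round the frequencies by $O(L^{1/2}/m)$. This makes the $g_a$ functions on $\Omega$ and changes the expectation by $o(1)$.

For small $\delta>0$ put
$$f_a(\hat Tt,\zeta)=\delta^{-1}1_{[t_a,t_a+\delta]}(t)\,g_a(t,\zeta),\qquad\lambda=1/\hat T.$$
Consider
$$\hat T^{-1}\big\langle\overline{f_0},\,\lambda R_\lambda f_1\lambda R_\lambda f_2\cdots\lambda R_\lambda f_k\big\rangle.$$
This is the average, over $s_a\in[t_a,t_a+\delta]$, of
$$e^{-(s_k-s_0)}E\prod_ag_a(s_a,\zeta(\hat Ts_a)).$$
We have $\|f_a\|_*\le C_\delta\hat T^{1/2}$, and both normalised resolvents contract $\|\cdot\|_*$. Replacing the resolvents one at a time, Proposition 2.2 shows that these averages for $\mathcal G^0$ and $\mathcal G^1$ differ by $o(1)$.

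**Step 4.** *Removing the averages.* Write $g(t)=g_a(t,\zeta(\hat Tt))$. Apply Proposition 2.2 with $\lambda=1/(\delta\hat T)$ to $g_a$ multiplied by indicators of bounded time intervals. It shows that the average of $E|g(t+\theta)-g(t)|^2$ differs by $o(1)$ between the two dynamics, where $t$ is uniform on $[0,1]$ and $\theta$ is exponential with mean $\delta$.

For $\mathcal G^0$, this average vanishes as $L\to\infty$ and then $\delta\to0$, by Step 2 and the continuity of $\mathfrak h$. By stationarity, the expectation depends on $t$ only through rounding errors $o(1)$. Hence, for $\mathcal G^1$ as well,
$$\lim_{\delta\to0}\limsup_{L\to\infty}\frac1\delta\int_0^\delta E|g(t_a+\theta)-g(t_a)|\,d\theta=0.$$
We may therefore let $\delta\to0$ in Step 3. This gives $\mathfrak h^1_L\Rightarrow\mathfrak h$, and Step 1 completes the proof. ∎

*Proof of Corollary 1.2.* The variable $\mathfrak h(1,0)$ has the Baik–Rains law [BR, CFS], and $(\chi L/2)^{3/2}=\beta\chi^2T$. This gives the first claim. For compactly supported $\varphi$, the second follows by summation by parts. It extends to Schwartz functions because the variance of the field is $\chi$ times a Riemann sum for $\int\varphi^2$. ∎

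## Appendix A. Last passage estimates

### A.1 Proof of Lemma 3.1

On $\mathbb Z$, independent gaps with $P(g\ge i)=w^{-i}$ are stationary for (2.2). Each gap is an M/M/1 queue. By Burke's theorem [OY], each $Y_k$ is a Poisson process of rate $w$. The time reversal is the mirror dynamics.

**Step 1.** *Reduction to $\mathbb Z$.* The law of the gaps under $\pi$ is that of independent gaps conditioned on an event of probability at least $N^{-C}$. Bernstein's inequality shows that a state is regular w.o.p. Stationarity and the polynomial bound on the total jump rate then give (i).

By the local limit theorem, the gaps in a window of $N^{1/2}$ labels have a bounded density with respect to independent gaps. The total variation distance between the two laws is $o(1)$.

While cell occupations are at most $\ell^3$, a discrepancy between two copies advances by at most $\ell^3$ labels, at rate at most $2\ell^3$. Up to time $N^{1/10}$, the circle can thus be coupled locally, w.o.p., to a process on $\mathbb Z$ whose law has a bounded density with respect to the stationary one. It suffices to prove (ii)–(iv) for the stationary process on $\mathbb Z$.

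**Step 2.** *Starting points.* Locally uniformly in $w>1$, we claim that
$$P\big(\text{some maximiser }j\text{ in (2.2) has }|j-k+vt|\ge u\big)\le C\exp\big(-c\min\{u^3/t^2,u\}\big).\tag{A.1}$$
We follow the method of [EJS], which was applied to Poisson lines in [BSS].

Let $Y_0(0)=0$. Let $G(a,b)$ be the value of $Y_k(t)$ when $Y_0$ is a Poisson process of rate $e^a$ and the initial gaps at positive labels have parameter $e^b$. Couple these systems monotonically in both parameters. Changing the law of the first $k$ gaps from parameter $e^b$ to $e^a$, and using Burke's theorem, gives
$$Ee^{(b-a)G(a,b)}=e^{\Psi(b)-\Psi(a)},\qquad\Psi(a)=te^a+k\log(1-e^{-a}).\tag{A.2}$$

Let $a=\log w$. If some maximiser is positive, then $G(a,a-\epsilon)=G(a-2\epsilon,a-\epsilon)$. By Cauchy–Schwarz and (A.2), this has probability at most
$$\exp\big(\Psi(a-\epsilon)-\tfrac12\Psi(a)-\tfrac12\Psi(a-2\epsilon)\big).$$
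If some maximiser is non-positive, then $G(a+\epsilon,a)=G(a+\epsilon,a+2\epsilon)$. This has probability at most
$$\exp\big(\tfrac12\Psi(a)+\tfrac12\Psi(a+2\epsilon)-\Psi(a+\epsilon)\big).$$

Now $\Psi''(a)=w(vt-k)/v$. Use the first bound with $k\approx vt-u$ and the second with $k\approx vt+u$, taking $\epsilon=c\min\{u/t,1\}$. Translation invariance gives (A.1).

**Step 3.** *Paths.* Apply (A.1), with radius $u/10$, between all pairs of integer times. By stationarity, this localises every maximising path that ends at an integer time.

Any other maximising path in (ii) or (iv) is trapped between two such paths, one on either side. Indeed, if it crossed one of them, the two could be spliced to give another maximising path of the kind already localised. This proves (ii) and (iv).

**Step 4.** *Heights.* Use (A.2) at time $\theta$, with $|k-v\theta|\le3$ and $\epsilon=t^{-1/3}$. Then
$$\Psi(a\pm\epsilon)-\Psi(a)=\pm\epsilon(w\theta+\gamma k)+O(1).$$
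Markov's inequality gives, w.o.p.,
$$\pm\big(G(a,a\pm\epsilon)-w\theta-\gamma k\big)\le\ell t^{1/3}.$$

By (A.1) for the parameters $a$ and $a-\epsilon$, and by monotonicity, the maximisers of $G(a,a)$ and $G(a,a-\epsilon)$ are at most $2u$ w.o.p. Hence $G(a,a)$ differs from $G(a,a\pm\epsilon)$ by at most the total change in the first $2u$ gaps. This is $\lesssim\epsilon u\lesssim t^{1/3}$ w.o.p., which proves (iii). ∎

### A.2 Proof of Lemma 3.2

We need a coupling of two stationary solutions. It is a case of the multi-line construction of Ferrari and Martin [FM]. Its use for bounding the probability of a local maximum comes from [BBS]; see also [GJR].

**Lemma A.1.** *Let $1<w_-<w_+$. There are stationary solutions $Y^\pm$ with parameters $w_\pm$, driven by the same clocks, with the following property. At any fixed time, the gaps of $Y^+$ to the right of a given label are independent of the gaps of $Y^-$ to its left.*

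*Proof.* Let $I$ be independent of $Y^+(0)$ and of the clocks, with independent gaps of parameter $w_-$. Put
$$Y^-_k=Y^+_k+\max_{j\le k}(I_j-Y^+_{j-1}).\tag{A.3}$$
These are the departure times of a queue with geometric interarrival and service times. By the discrete Burke theorem, their gaps are independent with parameter $w_-$. The asserted independence holds at time zero, since the gaps of $Y^-$ up to a label depend only on the inputs up to that label.

Whenever a ring moves the labels $k,\dots,k'$ of $Y^+$, let label $k'+1$ of $I$ ring. Up to a shift of one label, these new rings are the clocks of the time reversal of $Y^+$. On $[0,t]$ they are therefore Poisson and independent of the gaps of $Y^+(t)$. So the joint law of the gaps of $(Y^+,I)$ is stationary.

It remains to check that (A.3) evolves with the original clocks. Labels below $k$ do not move. For $k\le i\le k'$, formula (A.3) gives $Y^-_i=\max(Y^-_k,I_i)$ before the ring and $\max(Y^-_k+1,I_i)$ after it.

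For $i>k'$, the term $j=k'+1$ in (A.3) is unchanged. It dominates every term that changes, both before and after the ring. So $Y^-_i$ does not move, and it was already larger than $Y^-_k$. This is exactly the effect of a ring of label $k$ on $Y^-$. ∎

*Proof of Lemma 3.2.* We may assume $\sigma^2\le s^{2/3}/2$.

**Step 1.** *Comparison with random walks.* Let $\tau$ be the horizon, and take $w_\pm=w\pm C\ell s^{-1/3}$ in Lemma A.1. Fix a label $k_0$. Consider end labels within $4s^{2/3}$ of $k_0$, and starting labels $j$ with $|k_0-j-v\tau|\le2\ell\tau^{2/3}$.

By (A.1), w.o.p. the maximisers for $Y^+$ lie to the left of all these $j$, and those for $Y^-$ lie to the right. Exchanging the ends of two crossing paths gives, for end labels $k<k'$,
$$Y^+_{k'}(\tau)-Y^+_k(\tau)\le\mathsf L(j;k',\tau)-\mathsf L(j;k,\tau)\le Y^-_{k'}(\tau)-Y^-_k(\tau).$$

Rotate the clocks by a half turn, which exchanges starting and end labels. Fix $j_0\in J$ and put $A_k(i)=\mathsf L(i;k,\tau)+\gamma i$. We obtain random walks $S,S'$ such that w.o.p., for all $j\in J$ and all $k$ in the definition of exposure,
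$$A_k(i)-A_k(j)\ge S_i-S_j\qquad(j\le i\le j+s^{2/3}),$$
$$A_k(i)-A_k(j)\ge S'_i-S'_j\qquad(j-s^{2/3}\le i\le j).$$
Their steps are $\gamma$ minus geometric variables of mean $\gamma+O(\ell s^{-1/3})$. The steps of $S$ to the right of $j_0$ are independent of those of $S'$ to its left.

**Step 2.** *Gaussian approximation.* Put $q=\lfloor s^{2/3}/2\rfloor$. Both walks oscillate by $\lesssim\sigma$ on $J$ w.o.p. If $J$ contains a $\sigma$-exposed label, then $y+S$ exceeds its value at $j_0$ by $\lesssim\sigma$ on $[j_0,j_0+q]$. The same holds for $y+S'$ on $[j_0-q,j_0]$.

Couple the steps monotonically to geometric variables with the limiting value of $w$. W.o.p. this changes every sum of the first $i$ steps by $\lesssim1+is^{-1/3}$. The approximation of [KMT] then replaces the two walks by independent Brownian motions, with error at most $\ell$ w.o.p.

Thus, up to a negligible error,
$$p^+\le\Pi(y^{\rm right})\,\Pi(y^{\rm left}),$$
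where
$$\Pi(f)=P\big(B_i+f_i\le\sigma'+\delta i\ \text{ for }1\le i\le q\big).$$
Here $B$ is a Brownian motion with a fixed variance, $\sigma'\lesssim\sigma$ and $\delta\lesssim s^{-1/3}$. The sequences $y^{\rm right}$ and $y^{\rm left}$ are the increments of $y$ from $j_0$. By mirror symmetry, again up to a negligible error,
$$p^-\le\Pi(-y^{\rm right})\,\Pi(-y^{\rm left}).$$

**Step 3.** *Log-concavity.* Gaussian measures are log-concave [Pr], so $\Pi(f)\Pi(-f)\le\Pi(0)^2$ for every $f$. The reflection principle gives
$$\Pi(0)\lesssim\sigma'(q^{-1/2}+\delta)\lesssim\sigma s^{-1/3}.$$
Hence $p^+p^-\lesssim\sigma^4s^{-4/3}$. ∎
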